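\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\thr}{\varsigma}
\newcommand{\sloc}{\mathrm{sloc}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\MM}{\mathcal{M}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\supp}{supp}

\title[Euclidean lower bounds without ellipticity]{Spectral multipliers of differential operators: Euclidean lower bounds without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\opL$ be a self-adjoint scalar differential operator with smooth coefficients on a $d$-dimensional manifold. If $\opL$ is elliptic or a sub-Laplacian, it is known that a multiplier theorem of Mihlin--H\"ormander type on $L^p$ requires at least $d|1/p-1/2|$ derivatives. We prove this for every operator, of any order, that is not locally tangent to a foliation. This includes all hypoelliptic operators of positive order and all operators with compact resolvent. In the same generality we obtain the Euclidean necessary conditions for Bochner--Riesz means and wave propagators, and we show that the spectral projections are not uniformly bounded on $L^p$ when $p\neq2$ and $d\geq2$.
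\end{abstract}

\maketitle

\section{Introduction}

The model for the theory of spectral multipliers is the Laplacian $\opL=-\Delta$ on $\R^d$. Fix a nonzero $\eta\in C_c^\infty((0,\infty))$, write $L^\infty_s$ for the $L^\infty$ Sobolev space of order $s\geq0$, and set
\[
\|F\|_{L^\infty_{s,\sloc}}=\sup_{t>0}\|\eta\,F(t\,\cdot)\|_{L^\infty_s}.
\]
For $1<p<\infty$, the Mihlin--H\"ormander theorem and interpolation give
\begin{equation}\label{eq:mh}
\|F(|\opL|)\|_{p\to p}\leq C\,\|F\|_{L^\infty_{s,\sloc}}\qquad\text{for all }F\in C_c^\infty((0,\infty))
\end{equation}
when $s>d|1/p-1/2|$, and \eqref{eq:mh} fails when $s<d|1/p-1/2|$. Likewise, Bochner--Riesz means of order $\delta$ are unbounded on $L^p$ when $\delta<d|1/p-1/2|-1/2$, and the wave propagator loses $(d-1)|1/p-1/2|$ derivatives. By Fefferman's theorem \cite{Fef}, the spectral projections are unbounded on $L^p$ when $p\neq2$ and $d\geq2$.

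We ask whether any differential operator in $d$ variables can do better. Throughout, $M$ is a smooth $d$-dimensional manifold without boundary, equipped with a smooth positive density. The operator $P$ is a formally self-adjoint scalar differential operator of order $m\geq1$ on $M$ with smooth complex coefficients, and $\opL$ is any self-adjoint extension of $P|_{C_c^\infty(M)}$. We do not assume positivity, which explains the absolute value in \eqref{eq:mh}. Let $\thr(\opL)$ be the infimum of the $s$ for which \eqref{eq:mh} holds for every $p\in(1,\infty)$. The usual variants of this threshold, defined with $L^2$ Sobolev norms or with a weak type $(1,1)$ endpoint, are at least as large.

For elliptic operators the answer is classical. Bounds for functions of $\opL$ can be transplanted to the constant coefficient operator obtained by freezing the principal symbol at a point \cite{Mit,KST}, with the following consequence.

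\begin{thm}[Mityagin; Kenig, Stanton and Tomas]\label{thm:kst}
Let $P$ be elliptic and $M$ compact. Then $\thr(\opL)\geq d/2$. If $d\geq2$ and $p\neq2$, the spectral projections of $\opL$ are not uniformly bounded on $L^p$.
\end{thm}

Without ellipticity the frozen symbol may depend on fewer than $d$ variables, and this argument no longer detects the dimension. For homogeneous sub-Laplacians, the bound $\thr(\opL)\geq d/2$ was proved by M\"uller and Stein on Heisenberg groups \cite{MS}, and by Martini and M\"uller on all $2$-step groups \cite{MM}. The most general result known to us is the following \cite{MMN}.

\begin{thm}[Martini, M\"uller and Nicolussi Golo]\label{thm:mmn}
Let $P$ be a real second-order operator in divergence form, whose principal symbol is nonnegative and bracket-generating at some point. If \eqref{eq:mh} holds, then $s\geq d|1/p-1/2|$. Moreover, spectrally localised estimates for $\cos(t\sqrt{\opL})$ on $L^p$ lose at least $(d-1)|1/p-1/2|$ derivatives.
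\end{thm}

The bound $d/2$ is attained in many cases, most recently on the Engel group \cite{HY}, but not in all \cite{Yang}. The proof of Theorem \ref{thm:mmn} depends on sub-Riemannian geometry, through Agrachev's theorem on regular points of the exponential map \cite{Agr}. It does not cover operators of higher order, although multiplier theorems are available for many of them, such as maximally subelliptic operators \cite{Zha}. In particular, Hebisch and Zienkiewicz \cite{HZ} proved that $\thr(\opL)\leq d/2$ for positive Rockland operators on products of generalized Heisenberg groups. As far as we know, the sharpness of their theorem was open even for $X^4+Y^4$ on the first Heisenberg group.

We settle the question for all operators. There is one obvious obstruction: the Laplacian in $k<d$ of the variables of $\R^d$ has threshold $k/2$. Say that $P$ \emph{involves at most $k$ variables} in a chart if it contains no derivatives with respect to $x_{k+1},\dots,x_d$ there. Its coefficients may depend on all the variables. The \emph{effective dimension} $n(P)$ is the least $k$ such that the domains of these charts have dense union in $M$. Clearly $1\leq n(P)\leq d$.

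\begin{thm}\label{thm:main}
Let $n=n(P)$, $p\in[1,\infty]$ and $s,\delta\geq0$.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item If \eqref{eq:mh} holds, then $s\geq n|1/p-1/2|$. In particular $\thr(\opL)\geq n/2$.
\item If the operators $(1-t|\opL|)_+^\delta$ are bounded on $L^p$ uniformly for small $t>0$, then $\delta\geq n|1/p-1/2|-1/2$.
\item Let $\chi\in C_c^\infty((0,\infty))$ be nonnegative and nonzero. If
\[
\bigl\|\chi(t^m|\opL|)\,e^{ir|\opL|^{1/m}}\bigr\|_{p\to p}\leq C\,(1+|r|/t)^s
\]
for all small $t>0$ and small $r\in\R$, then $s\geq(n-1)|1/p-1/2|$.
\item If $n\geq2$ and $p\neq2$, then $\limsup_{\lambda\to\infty}\|\mathbf 1_{[0,\lambda)}(|\opL|)\|_{p\to p}=\infty$.
\end{enumerate}
\end{thm}

No hypoellipticity or constant rank condition is assumed. None of the exponents can be raised, as the Laplacian in $n$ variables shows (for (ii), at least when $p=1$). The usual hypotheses of spectral theory force $n(P)=d$, as we check in Section \ref{s:full}.

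\begin{cor}\label{cor:main}
Theorem \ref{thm:main} holds with $n=d$ if $P$ is hypoelliptic and of positive order on some nonempty open set, or if $\opL$ has compact resolvent. In particular $\thr(\opL)\geq d/2$ for every positive Rockland operator on a graded group of dimension $d$, and $\thr(\opL)=d/2$ for all the operators treated in \cite{HZ}.
\end{cor}

The proof begins in Section \ref{s:model} with a rescaling that turns $P$ into a semiclassical operator. Its limiting symbol is a polynomial $q$ in a bracket-generating family of vector fields. The weights of the rescaling are extracted from $P$ by an extremal procedure, reminiscent of Catlin's multitype \cite{Cat}. In Section \ref{s:phase} we apply stationary phase to averages of the propagator, as is done for sub-Laplacians in \cite{MM,MMN}. Everything then depends on finding a nondegenerate critical point.

Such a point is found in Section \ref{s:flow}. The difficulty is that $q$ need not be positive or convex, and its Hessian determinant may vanish identically. We show that, if the Hamiltonian flow is everywhere degenerate, then the level sets of $q$ are ruled by lines in directions along which $q$ is not invariant. We also show that such a ruling is incompatible with any $L^p$ bound of the kind assumed in Theorem \ref{thm:main}. This last step uses Fefferman's Kakeya argument, which Kenig and Tomas \cite{KT} applied to functions of quadratic polynomials.

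The restriction to scalar operators matters: the system $\operatorname{diag}(-\partial_1^2,-\partial_2^2)$ on $\R^2$ involves both variables but has threshold $1/2$. We do not know whether Corollary \ref{cor:main} extends to all hypoelliptic systems.

\section{The semiclassical model}\label{s:model}

For a real polynomial $q$ on $\R^N$, set
\[
I(q)=\{v\in\R^N:\partial_vq\equiv0\},\qquad V(q)=I(q)^\perp=\operatorname{span}\{\nabla q(\xi):\xi\in\R^N\}.
\]
We write $D=-i\partial$ and $\opL_h=h^{2m}\opL$. Given $k\leq d$, we split $x=(x',x'')\in\R^k\times\R^{d-k}$ and identify $\R^k$ with $\R^k\times\{0\}$.

\begin{prp}\label{prp:model}
There exist an integer $k$ with $n(P)\leq k\leq d$, a ball $B\subseteq\R^d$ centred at $0$, a real polynomial $q$ on $\R^k$, smooth real vector fields $Y_1,\dots,Y_k$ on $B\cap\R^k$ and, for small $h>0$, linear isometries $J_h:L^2(B)\to L^2(M)$, with the following properties.
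\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item The polynomial $q$ is homogeneous of degree $2m$ for dilations with positive weights, and $Y_j(0)=\partial_j$. The fields $Y_v=\sum_jv_jY_j$, $v\in V(q)$, and their iterated commutators span $\R^k$ at every point.
\item $J_hC_c^\infty(B)\subseteq C_c^\infty(M)$, and $\|J_h^*TJ_h\|_{p\to p}\leq C\|T\|_{p\to p}$ for all $p$ and all bounded operators $T$ on $L^2(M)$, with $C$ independent of $h$.
\item On $C_c^\infty(B)$ we have $\opL_hJ_h=J_hP_h$, where $P_h=\sum_{|\alpha|\leq m}c_{\alpha,h}(x)(hD)^\alpha$. As $h\to0$, the $c_{\alpha,h}$ converge in $C^\infty(\overline B)$ to the coefficients of
\[
H(x,\xi)=q\bigl(\xi'\cdot Y_1(x'),\dots,\xi'\cdot Y_k(x')\bigr).
\]
\end{enumerate}
\end{prp}

We first choose the weights. By the definition of $n=n(P)$, there is a nonempty open set $\Omega$ containing no chart in which $P$ involves at most $n-1$ variables. Given a frame $X_1,\dots,X_d$ of real vector fields on a nonempty open set $U\subseteq\Omega$, write
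\[
[X_i,X_j]=\sum_lc_{ij}^lX_l,\qquad P=\sum_{|\alpha|\leq m}a_\alpha\,(-iX_1)^{\alpha_1}\cdots(-iX_d)^{\alpha_d}.
\]
Real numbers $w_1,\dots,w_d\geq2$ are \emph{admissible weights} for the frame if
\begin{equation}\label{eq:adm}
w_l\leq w_i+w_j-1\ \text{ whenever }c_{ij}^l\not\equiv0,\qquad w\cdot\alpha\leq2m\ \text{ whenever }a_\alpha\not\equiv0.
\end{equation}
For $x\in U$ we then define a polynomial and a bilinear bracket on $\R^d$ by
\[
q_x(\xi)=\sum_{w\cdot\alpha=2m}a_\alpha(x)\xi^\alpha,\qquad[e_i,e_j]_x=\sum_{l\,:\,w_l=w_i+w_j-1}c_{ij}^l(x)e_l.
\]
Give $X_j$ weight $w_j$ and functions weight $0$. By \eqref{eq:adm}, interchanging two factors in a product of functions and fields produces only terms of smaller weight. Since $P$ is formally self-adjoint, it follows that $q_x$ is real. It also follows that a smooth invertible linear change of the fields of one weight preserves admissibility, and transforms $q_x$ and $[\cdot,\cdot]_x$ by the corresponding linear change of variables.

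Let $\hh_x$ be the smallest subspace of $\R^d$ that contains $V(q_x)$ and is closed under $[\cdot,\cdot]_x$. By homogeneity, $V(q_x)$ and $\hh_x$ are graded: each is the sum of its intersections with the spaces $\operatorname{span}\{e_j:w_j=w\}$.

\begin{lem}\label{lem:weights}
There exist $k\geq n$ and a frame with admissible weights such that $\hh_x=\R^k$ for all $x\in U$, and $w_j=\max_iw_i$ for all $j>k$.
\end{lem}

\begin{proof}
Call a frame with admissible weights \emph{good} if, for all $x\in U$, the space $\hh_x$ contains every $e_j$ with $w_j<\bar w=\max_iw_i$. A coordinate frame with all weights equal to $2$ is good. Choose a good frame for which $k=\max_x\dim\hh_x$ is as large as possible.

The space $\hh_x$ is spanned by iterated brackets of the vectors $\nabla q_x(\xi)$, and these depend smoothly on $x$. After shrinking $U$, it is therefore a smooth subbundle of rank $k$. Shrinking $U$ again, reordering, and changing the fields of weight $\bar w$ among themselves, we obtain $\hh_x=\R^k$ on $U$ and $w_j=\bar w$ for $j>k$. It remains to exclude $k<n$.

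Suppose that $k<n$, and replace $w_{k+1},\dots,w_d$ by a common value $w'\geq\bar w$. The only inequalities in \eqref{eq:adm} that can fail as $w'$ increases are those attached to the coefficients
\begin{equation}\label{eq:bad}
a_\alpha\ \text{ with }\alpha''\neq0,\qquad c_{ij}^l\ \text{ with }i,j\leq k<l.
\end{equation}
These do not all vanish identically. Otherwise $P$ would be a polynomial in $X_1,\dots,X_k$, which would span an involutive distribution, and the Frobenius theorem would contradict the choice of $\Omega$.

For each coefficient in \eqref{eq:bad} that is not identically zero, the inequality is strict at $w'=\bar w$. Indeed, equality would imply that, for some $x$, either $q_x$ depends on $\xi''$ or $[e_i,e_j]_x\notin\R^k$. Hence there is a largest admissible $w'$, it satisfies $w'>\bar w$, and for this value one of these inequalities is an equality.

Denote the new objects by a tilde. Since $\tilde\hh_x$ is graded and $w'>\bar w$, the projection of $\tilde\hh_x$ onto $\R^k$ equals $\tilde\hh_x\cap\R^k$. This space contains $V(q_x)$, because $\tilde q_x(\xi',0)=q_x(\xi')$. It is closed under the old bracket, which on $\R^k$ is the projection of the new one. So $\tilde\hh_x\supseteq\R^k$ for all $x$, and the new weights are good.

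At a point $x$ where the coefficient giving equality is nonzero, either $\tilde q_x$ depends on $\xi''$, or some new bracket of two vectors of $\R^k$ lies outside $\R^k$. In both cases $\dim\tilde\hh_x>k$, a contradiction.
\end{proof}

The rescaling that follows is of a familiar kind (cf.\ \cite{NSW}). We give the details because the weights need not be integers.

\begin{proof}[Proof of Proposition \ref{prp:model}]
Take the frame of Lemma \ref{lem:weights} and fix $x_0\in U$. Put $q=q_{x_0}$, which depends only on $\xi'$, and $\nu_j=w_j-1\geq1$. For small $h$ the map
\[
\Phi_h(x)=\exp\Bigl(\sum_jh^{\nu_j}x_jX_j\Bigr)(x_0)
\]
is a diffeomorphism of a neighbourhood of the closed unit ball onto an open subset of $U$. Let $Y_j^h$ be the pull-back of $h^{\nu_j}X_j$. The structure functions of the frame $(Y_j^h)$ are
\[
c_{ij}^{l,h}=h^{w_i+w_j-w_l-1}\,c_{ij}^l\circ\Phi_h.
\]
They converge in $C^\infty$ to the structure constants of $[\cdot,\cdot]_{x_0}$. These constants vanish unless $i,j,l\leq k$: the equality $w_l=w_i+w_j-1$ forces $w_i,w_j<\bar w$, hence $i,j\leq k$, and $\R^k$ is closed under the bracket.

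Define matrices $A_h$ by $\partial_j=\sum_l(A_h)_{lj}Y_l^h$. The radial field $\sum_ix_i\partial_i$ equals $\sum_ix_iY_i^h$, and its commutator with $\partial_j$ is $-\partial_j$. Expanding this identity in the frame shows that $Z(t)=tA_h(tx)$ solves
\[
Z'(t)=\mathrm{Id}-C_h(t,x)Z(t),\qquad Z(0)=0,\qquad(C_h)_{lj}=\sum_ix_ic_{ij}^{l,h}(tx).
\]
Hence $A_h$ converges in $C^\infty$ to a block diagonal matrix $A_0(x)=\operatorname{diag}(A'(x'),\mathrm{Id})$ with $A_0(0)=\mathrm{Id}$. Choose $B$ so that $A_0$ is invertible on $\overline B$. Then the $Y_j^h$ converge in $C^\infty(\overline B)$ to a frame $(Y_j)$. The first $k$ fields involve only the variables $x'$, and $[Y_u,Y_v]=Y_{[u,v]_{x_0}}$. Since $\hh_{x_0}=\R^k$, this gives (a).

The pull-back of the density of $M$ is $h^{\nu}\rho_h(x)\,dx$, where $\nu=\sum_j\nu_j$ and $\rho_h$ converges in $C^\infty(\overline B)$ to a positive function. Let
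\[
J_hf=h^{-\nu/2}(\rho_h^{-1/2}f)\circ\Phi_h^{-1},
\]
extended by zero. Then $J_h$ is an isometry and $\|J_hf\|_p\|J_hg\|_{p'}\leq C\|f\|_p\|g\|_{p'}$, which gives (b). Finally, (c) follows from the formula
\[
P_h=\rho_h^{1/2}\sum_\alpha h^{2m-w\cdot\alpha}\,(a_\alpha\circ\Phi_h)\,(-ihY^h)^\alpha\,\rho_h^{-1/2}.\qedhere
\]
\end{proof}

We also need a transplantation result in the manner of \cite{KST,Mar}. Let $\|\cdot\|_{\MM_p}$ denote the $L^p$ Fourier multiplier norm.

\begin{prp}\label{prp:transplant}
For all $F\in C_0(\R)$ we have $\|F(q)\|_{\MM_p}\leq C\liminf_{h\to0}\|F(\opL_h)\|_{p\to p}$.
\end{prp}

\begin{proof}
Define contractions $E_h:L^2(\R^d)\to L^2(M)$ by $E_hf=J_h(\mathbf 1_B\,h^{-d/2}f(\cdot/h))$. Then $E_h^*E_h\to\mathrm{Id}$ strongly. Since $H(0,\xi)=q(\xi')$, Proposition \ref{prp:model}(c) gives
\[
\|\opL_hE_hf-E_hq(D')f\|_2\to0\qquad\text{for }f\in C_c^\infty(\R^d).
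\]
As $C_c^\infty(\R^d)$ is a core for $q(D')$, it follows that $F(\opL_h)E_h-E_hF(q(D'))\to0$ strongly when $F(\lambda)=(\lambda\pm i)^{-1}$. The functions $F$ with this property form a closed subalgebra of $C_0(\R)$, which is all of $C_0(\R)$ by the Stone--Weierstrass theorem. Thus
\[
\langle F(q(D'))f,g\rangle=\lim_{h\to0}\langle F(\opL_h)E_hf,E_hg\rangle\qquad\text{for }f,g\in C_c^\infty(\R^d),
\]
and Proposition \ref{prp:model}(b) concludes the proof.
\end{proof}

\section{Averages of the propagator}\label{s:phase}

In this section we prove parts (i)--(iii) of Theorem \ref{thm:main}. The case $p=2$ is trivial, and all four statements are invariant under duality. So from now on
\[
1\leq p<2,\qquad\sigma=1/p-1/2.
\]
It suffices to prove the theorem with the integer $k$ of Proposition \ref{prp:model} in place of $n$.

A \emph{bump} is an even, nonnegative, nonzero function $F\in C_c(\R)$. Call a real polynomial $q$ \emph{tame} if $\sup_{t>0}\|F(tq)\|_{\MM_p}<\infty$ for some bump $F$. Each of the hypotheses in (i)--(iii) provides a bump $F$ with $\limsup_{t\to0}\|F(t\opL)\|_{p\to p}<\infty$. (In (iii) take $r=0$. In (ii) with $\delta=0$, average the projections.) By Proposition \ref{prp:transplant}, the polynomial $q$ of Proposition \ref{prp:model} is then tame.

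Regard $H$ as a Hamiltonian in the variables $(x',\xi')$. For $\xi\in\R^k$, let $\Exp(\tau,\xi)\in\R^k$ be the position at time $\tau$ of the trajectory issuing from $(0,\xi)$. By Euler's identity, $\Sigma=\{q=1\}$ is a smooth hypersurface of $\R^k$, if nonempty.

\begin{prp}\label{prp:nondeg}
Suppose that $q$ is tame. After replacing $P$ by $-P$ if necessary, there exists $\xi_0\in\Sigma$ with the following property. Every neighbourhood of $(0,\xi_0)$ in $\R\times\Sigma$ contains a point $(\tau_*,\xi_*)$ with $\tau_*>0$ at which the restriction of $\Exp$ to $\R\times\Sigma$ has invertible differential.
\end{prp}

We take this for granted until Section \ref{s:flow}. Note that the change of sign does not affect $|\opL|$.

Since $P_h$ is symmetric, the imaginary parts of the $c_{\alpha,h}$ are $O(h)$ in $C^\infty(\overline B)$. Put $H_h(x,\xi)=\sum_\alpha\operatorname{Re}c_{\alpha,h}(x)\xi^\alpha$ and $H_0=H$. Fix a small ball $B_1\Subset B$ centred at $0$, and $\beta\in C_c^\infty(B_1)$ equal to $1$ near $0$. For $x\in B_1$, for $\xi\in\R^k$ near $\xi_0$, and for small $|\tau|$ and $h\geq0$, the method of characteristics solves
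\[
\partial_\tau S_h+H_h(x,\nabla_xS_h)=0,\qquad S_h(0,x,\xi)=x'\cdot\xi.
\]
We have $S_h\to S_0$ in $C^\infty$, and $S_0$ does not depend on $x''$. If the trajectory of $H_h$ issuing from $(y,\xi)$ has position $x$ at time $\tau$, then
\begin{equation}\label{eq:gen}
\nabla_\xi S_h(\tau,x,\xi)=y',\qquad\partial_\tau S_h(\tau,x,\xi)=-H_h(y,\xi).
\end{equation}
Since $H(0,\xi_0)=1$, we may assume that $\partial_\tau S_h\leq-1/2$ throughout.

The WKB construction (see \cite[Chapter 10]{Zwo}) consists in solving finitely many linear transport equations along these trajectories. Their coefficients are bounded in $C^\infty$ uniformly in $h$. For small $|\tau|$ it gives amplitudes $a_h(\tau,x,\xi)$, bounded in $C^\infty$ and with $x$-support in a fixed compact subset of $B_1$, such that
\[
a_h(0,x,\xi)=\beta(x),\qquad(hD_\tau+P_h)(e^{iS_h/h}a_h)=O(h^{k+2}).
\]
The leading term of $a_h$ is $\beta(y)$ times the exponential of a bounded function.

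Now choose $(\tau_*,\xi_*)$ as in Proposition \ref{prp:nondeg}, inside the range of this construction and with $x_*=\Exp(\tau_*,\xi_*)\in B_1$. For a smooth cutoff $\gamma$ supported near $\xi_*$, set
\[
u_h(\tau,x)=h^{-k/2}\int_{\R^k}e^{iS_h(\tau,x,\xi)/h}a_h(\tau,x,\xi)\gamma(\xi)\,d\xi,\qquad f_h=u_h(0,\cdot).
\]
Then $f_h(x)=h^{-k/2}\beta(x)\hat\gamma(-x'/h)$, so
\begin{equation}\label{eq:f}
\|f_h\|_2\lesssim1,\qquad\|f_h\|_p\lesssim h^{k\sigma}.
\end{equation}
The functions $J_hu_h(\tau,\cdot)$ belong to $C_c^\infty(M)$. Whichever self-adjoint extension was chosen, Duhamel's formula therefore gives, uniformly in $\tau$,
\begin{equation}\label{eq:duhamel}
\|e^{-i\tau\opL_h/h}J_hf_h-J_hu_h(\tau,\cdot)\|_2=O(h).
\end{equation}

Let $\theta$ be a smooth real function near $\tau_*$ with $\theta'(\tau_*)=1$, and let $b$ be a smooth cutoff supported near $\tau_*$. Define
\[
K_h(\lambda)=\int b(\tau)e^{i(\theta(\tau)-\tau\lambda)/h}\,d\tau,\qquad W_h(x)=\int b(\tau)e^{i\theta(\tau)/h}u_h(\tau,x)\,d\tau.
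\]
We always take $b,\gamma\geq0$ with $b(\tau_*)\gamma(\xi_*)>0$, and we assume that $\tau>0$ and $3/4\leq\theta'(\tau)\leq5/4$ on $\supp b$. Integration by parts gives
\begin{equation}\label{eq:tail}
\sup_{\lambda\notin[1/2,2]}|K_h(\lambda)|=O(h).
\end{equation}

\begin{lem}\label{lem:osc}
There is $c_0>0$ such that, for each $\theta$ as above, the following hold if the supports of $b$ and $\gamma$ are small enough.
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item Both $K_h(\opL_h)J_hf_h$ and $K_h(|\opL_h|)J_hf_h$ equal $J_hW_h+O(h)$ in $L^2(M)$.
\item $\|W_h\|_\infty\lesssim1$.
\item If $|\theta''(\tau_*)|\leq c_0$, then $|W_h|\gtrsim h^{1/2}$ on a fixed neighbourhood of $x_*$ in $B$.
\end{enumerate}
\end{lem}

\begin{proof}
The claim for $K_h(\opL_h)$ follows from \eqref{eq:duhamel}. In the same way, $K_h(-\opL_h)J_hf_h$ equals $J_h\int b(\tau)e^{i\theta(\tau)/h}u_h(-\tau,\cdot)\,d\tau+O(h)$. Here the phase $\theta(\tau)+S_h(-\tau,x,\xi)$ has $\tau$-derivative at least $1$, so this term is $O(h)$. By \eqref{eq:tail}, $K_h(|\lambda|)=K_h(\lambda)+K_h(-\lambda)+O(h)$ uniformly in $\lambda$. This proves (a).

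The function $h^{k/2}W_h(x)$ is an oscillatory integral in the $k+1$ variables $(\tau,\xi)$, with phase $\theta(\tau)+S_h(\tau,x,\xi)$. Take $h=0$ and $x=x_*$. By \eqref{eq:gen}, the gradient of the phase is $(\theta'(\tau)-H(y,\xi),\,y')$, where $y=y(\tau,\xi)$ is the initial point of the trajectory. So $(\tau_*,\xi_*)$ is a critical point.

Suppose that $\theta''(\tau_*)=0$ and that $(\dot\tau,\dot\xi)$ lies in the kernel of the Hessian. The corresponding variation of $y'$ vanishes, and hence $\nabla q(\xi_*)\cdot\dot\xi=0$. Thus $(\dot\tau,\dot\xi)$ is tangent to $\R\times\Sigma$. Since the endpoint $x_*$ is fixed, we also have $d\Exp(\dot\tau,\dot\xi)=0$. By the choice of $(\tau_*,\xi_*)$, this gives $(\dot\tau,\dot\xi)=0$. Consequently the Hessian is nondegenerate when $|\theta''(\tau_*)|$ is at most some $c_0>0$. It has rank at least $k$ for every $\theta$, because $\theta''$ affects only one entry.

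In the nondegenerate case the critical point persists for $x$ near $x_*$ and small $h$, and the amplitude is bounded below there. The stationary phase formula \cite[Theorem 7.7.5]{Hor} is uniform under $C^\infty$-small changes of the phase. It gives $|W_h(x)|\gtrsim h^{-k/2}h^{(k+1)/2}$, which is (c).

For (b), make a linear change of the variables $(\tau,\xi)$ so that the Hessian in $k$ of them is nondegenerate. When $x'$ is near $x'_*$, stationary phase in these variables bounds the integral by $O(h^{k/2})$. For the remaining $x$, \eqref{eq:gen} shows that $\nabla_\xi S_0(\tau_*,x,\xi_*)$ stays away from zero. So does $\nabla_\xi S_h$ on small enough supports, and we integrate by parts.
\end{proof}

Suppose that $|\theta''(\tau_*)|\leq c_0$ and that $\sup_{\lambda\geq0}|G_h(\lambda)-K_h(\lambda)|=O(h)$. Then $J_h^*G_h(|\opL_h|)J_hf_h=W_h+O(h)$ in $L^2(B)$, hence also in $L^p(B)$. Lemma \ref{lem:osc}(c), \eqref{eq:f} and Proposition \ref{prp:model}(b) yield
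\begin{equation}\label{eq:lower}
\|G_h(|\opL_h|)\|_{p\to p}\gtrsim h^{1/2-k\sigma}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Take $\theta(\tau)=\tau+c_0(\tau-\tau_*)^2/2$ and $G_h=\eta_1K_h$, where $\eta_1\in C_c^\infty((0,\infty))$ equals $1$ on $[1/2,2]$. By \eqref{eq:tail}, the estimate \eqref{eq:lower} applies. Van der Corput's lemma gives $\|G_h^{(j)}\|_\infty\lesssim_jh^{1/2-j}$, so $\|G_h\|_{L^\infty_{s,\sloc}}\lesssim h^{1/2-s}$ by interpolation. This norm is dilation invariant. Hence \eqref{eq:mh} and \eqref{eq:lower} imply $s\geq k\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Take $\theta(\tau)=\tau$, so that $K_h(\lambda)=\hat b((\lambda-1)/h)$. As $\supp b\subseteq(0,\infty)$, the function
\[
g(t)=\frac1{\Gamma(\delta+1)}\int b(\tau)(i\tau)^{\delta+1}e^{-i\tau t}\,d\tau
\]
is in the Schwartz class, and $\int_\R g(t)(t-y)_+^\delta\,dt=\hat b(y)$. Put
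\[
G_h(\lambda)=h^{-\delta-1}\int_{1/2}^2g\bigl((t-1)/h\bigr)(t-\lambda)_+^\delta\,dt.
\]
Integrating over all of $\R$ instead would give $K_h(\lambda)$. The difference is $O(h)$ uniformly for $\lambda\geq0$, by the rapid decay of $g$. The hypothesis gives $\|G_h(|\opL_h|)\|_{p\to p}\lesssim h^{-\delta}$, and \eqref{eq:lower} implies $\delta\geq k\sigma-1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
If $m=1$ then $n=1$, and there is nothing to prove. Let $m\geq2$. By rescaling $t$ we may assume that $\chi(1)>0$. Put $\varphi(\lambda)=m\tau_*\lambda^{1/m}$ and $G_h=\chi e^{-i\varphi/h}$. The hypothesis, with $t=h^2$ and $r=-m\tau_*h$, gives
\begin{equation}\label{eq:waveupper}
\|G_h(|\opL_h|)\|_{p\to p}\lesssim h^{-s}.
\end{equation}
Define $\theta$ by $\theta(\varphi'(\lambda))=\lambda\varphi'(\lambda)-\varphi(\lambda)$. Then $\theta'(\varphi'(\lambda))=\lambda$, so $\theta'(\tau_*)=1$ and $\theta''\neq0$. Stationary phase gives, uniformly on $\R$,
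\[
K_h(\lambda)=h^{1/2}\zeta\,c(\lambda)e^{-i\varphi(\lambda)/h}+O(h),
\]
where $\zeta$ is a unimodular constant, $0\leq c\in C_c((0,\infty))$ and $c(1)>0$.

Let $\omega_h$ be the spectral measure of $J_hf_h$ with respect to $\opL_h$. Its moments $\langle P_h^jf_h,f_h\rangle$ converge to $C\int q^j\gamma^2\,d\xi$, with $C>0$ independent of $j$. These are the moments of a compactly supported measure, to which $\omega_h$ therefore converges weakly. Since $q(\xi_*)=1$, we obtain $\int\chi c\,d\omega_h\gtrsim1$ for small $h$. By Lemma \ref{lem:osc}(a),
\[
\bigl|\langle G_h(|\opL_h|)J_hf_h,J_hW_h\rangle\bigr|=h^{1/2}\int\chi c\,d\omega_h+O(h)\gtrsim h^{1/2}.
\]
Lemma \ref{lem:osc} also gives $\|W_h\|_2\lesssim h^{1/2}$ and $\|W_h\|_\infty\lesssim1$, whence $\|W_h\|_{p'}\lesssim h^{1/2-\sigma}$. Together with \eqref{eq:f}, this shows that $\|G_h(|\opL_h|)\|_{p\to p}\gtrsim h^{-(k-1)\sigma}$. Comparison with \eqref{eq:waveupper} gives $s\geq(k-1)\sigma$.
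\end{proof}

\section{Nondegeneracy of the Hamiltonian flow}\label{s:flow}

Here we prove Proposition \ref{prp:nondeg} and Theorem \ref{thm:main}(iv). Recall that $1\leq p<2$. A family $(\mu_z)$ of bounded continuous functions on $\R^N$ is \emph{$\ell^2$-bounded}, with constant $C$, if
\[
\Bigl\|\Bigl(\sum_j|\mu_{z_j}(D)f_j|^2\Bigr)^{1/2}\Bigr\|_p\leq C\Bigl\|\Bigl(\sum_j|f_j|^2\Bigr)^{1/2}\Bigr\|_p
\]
for all finite choices of $z_j$ and $f_j\in L^2\cap L^p$. We use three standard facts.
\begin{enumerate}[label=(\Alph*),leftmargin=2.2em]
\item The translates of a multiplier $\mu$ form an $\ell^2$-bounded family, with constant $\lesssim\|\mu\|_{\MM_p}$. This follows from modulation and the Marcinkiewicz--Zygmund theorem.
\item The constant does not increase under bounded pointwise limits, by Fatou's lemma.
\item The constant does not increase if all the $\mu_z$ are composed with one affine map $A:\R^{N'}\to\R^N$ (cf.\ \cite{dL}). Indeed, $\mu_z(Ay+\epsilon y')$ is obtained by adding dummy variables and making an invertible affine change. Let $\epsilon\to0$ and discard $y'$.
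\end{enumerate}
In particular, (B) and (C) apply to the multiplier norm of a single function.

\begin{lem}\label{lem:kakeya}
Let $G\in C_c(\R)$ be nonnegative and nonzero. The family $G(y_2-uy_1)$, $u\in\R$, is not $\ell^2$-bounded on $\R^2$.
\end{lem}

\begin{proof}
We follow \cite{Fef}. The inverse Fourier transform $\check G$ is positive at $0$. After a dilation we may assume that $\operatorname{Re}\check G\geq c>0$ on $[-3,3]$.

Let $\epsilon>0$. The Besicovitch construction \cite[Chapter X, \S1]{Ste} gives finitely many rectangles $R_j$ of length $1$ with $\sum_j|R_j|=1$ and $|\bigcup_jR_j|<\epsilon$, whose translates $\tilde R_j$ by two units along their length are disjoint. Discard at most half of the total area and interchange the coordinates if necessary. We may then assume that $R_j$ has direction $v_j=(-u_j,1)$ with $|u_j|\leq1$.

The multiplier $G(y_2-u_jy_1)$ defines the operator $T_jf(x)=\int\check G(t)f(x-tv_j)\,dt$. Hence $|T_j\mathbf 1_{R_j}|\geq c/\sqrt2$ on $\tilde R_j$, and $\|(\sum_j|T_j\mathbf 1_{R_j}|^2)^{1/2}\|_p\gtrsim1$. On the other hand, $\|(\sum_j\mathbf 1_{R_j})^{1/2}\|_p\leq\epsilon^{1/p-1/2}$ by H\"older's inequality.
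\end{proof}

\begin{lem}\label{lem:moving}
Let $q_z$ be real polynomials on $\R^N$, of bounded degree, depending smoothly on a point $z$ of a manifold $Z$. Let $F$ be a bump. If the family $(F(tq_z))_{z\in Z}$ is $\ell^2$-bounded for each $t>0$, then $I(q_z)$ is constant on some nonempty open subset of $Z$.
\end{lem}

\begin{proof}
On a ball where $\dim I(q_z)$ is minimal, the spaces $I(q_z)$ form a smooth bundle. If this bundle is not constant, there are smooth curves $z(u)$ and $v(u)\in I(q_{z(u)})$ with $v'(0)\notin I(q_{z(0)})$. Choose $\xi$ so that the polynomial $g(y)=q_{z(0)}(\xi+yv'(0))$ is nonconstant. Choose $t$ so that $G=F(tg)$ is nonzero. Then $G\in C_c(\R)$. For each $u\in\R$,
\[
q_{z(\epsilon u)}\Bigl(\xi+y_1\frac{v(0)}\epsilon+y_2v'(0)\Bigr)=q_{z(\epsilon u)}\Bigl(\xi+y_1\frac{v(0)-v(\epsilon u)}\epsilon+y_2v'(0)\Bigr),
\]
and the right-hand side tends to $g(y_2-uy_1)$ as $\epsilon\to0$. The affine substitution on the left does not depend on $u$. By (B) and (C), the family $G(y_2-uy_1)$ is $\ell^2$-bounded, which contradicts Lemma \ref{lem:kakeya}.
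\end{proof}

\begin{lem}\label{lem:zero}
Let $q$ be a nonzero tame polynomial on $\R^N$, and let $\Gamma:Z\to\R^N$ be a smooth map with $q\circ\Gamma=0$. Then $\Gamma$ maps some nonempty open subset of $Z$ into an affine hyperplane.
\end{lem}

\begin{proof}
After shrinking $Z$, the order of vanishing of $q$ at $\Gamma(z)$ is a constant $j\geq1$. Let
\[
q_z(y)=\lim_{\epsilon\to0}\epsilon^{-j}q(\Gamma(z)+\epsilon y).
\]
This is a nonzero homogeneous polynomial of degree $j$, so $I(q_z)\neq\R^N$. By tameness and (A)--(C), the family $(F(tq_z))_z$ is $\ell^2$-bounded for each $t>0$. By Lemma \ref{lem:moving}, $I(q_z)$ equals a fixed proper subspace $I$ on some ball in $Z$.

For $|\alpha|=j-1$ we have $(\partial^\alpha q)\circ\Gamma\equiv0$. Differentiating this identity shows that $\partial_vq_z\equiv0$ for every $v$ in the range of $d\Gamma(z)$. So $\Gamma$ maps the ball into a translate of $I$.
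\end{proof}

\begin{prp}\label{prp:lines}
Let $q$ be a tame polynomial on $\R^k$. Then the set
\[
\RR=\{\xi\in\R^k:q\text{ is constant on }\xi+\R v\text{ for some }v\notin I(q)\}
\]
is nowhere dense.
\end{prp}

\begin{proof}
The set $\RR$ is semialgebraic, so it suffices to show that its interior is empty. Suppose that it is not. A semialgebraic family of nonempty sets has a semialgebraic selection, and a semialgebraic map on an open set is smooth on a dense open subset (see \cite{BCR}). Hence there are a nonempty open set $U$ and a smooth map $v:U\to\R^k\setminus I(q)$ such that
\begin{equation}\label{eq:ruling}
q(\xi+uv(\xi))=q(\xi)\qquad\text{for all }\xi\in U,\ u\in\R.
\end{equation}
Shrink $U$ so that the span $E$ of $v(U)$ has minimal dimension. Then $v(U')$ spans $E$ for every nonempty open $U'\subseteq U$.

Let $j$ be the degree in $y$ of the polynomial $q(\xi+y)$ on $\R^k\times E$. Since $E\not\subseteq I(q)$, we have $j\geq1$. The polynomial
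\[
\tilde q(\xi,y)=\lim_{R\to\infty}R^{-j}q(\xi+Ry)
\]
on $\R^k\times E$ is nonzero, and it is tame by (B) and (C). By \eqref{eq:ruling}, it vanishes on the image of the map $\Gamma(\xi,u)=(\xi,uv(\xi))$.

Suppose that an affine function $\ell_1(\xi)+\ell_2(y)$, with $\ell_2$ linear, vanishes on the image under $\Gamma$ of a nonempty open set. Varying $u$, we see that $\ell_1$ and $\ell_2\circ v$ both vanish on an open subset of $U$. Thus $\ell_1=0$ and $\ell_2=0$ on $E$. This contradicts Lemma \ref{lem:zero}.
\end{proof}

We return to the polynomial $q$ of Proposition \ref{prp:model}, which is nonconstant by part (a) of that proposition.

\begin{proof}[Proof of Proposition \ref{prp:nondeg}]
The set $\RR$ is invariant under the dilations for which $q$ is homogeneous. By Proposition \ref{prp:lines}, there is $\xi_0\notin\overline\RR$ with $|q(\xi_0)|=1$. We choose the sign of $P$ so that $q(\xi_0)=1$.

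For $(\tau,\xi)\in\R\times\Sigma$ near $(0,\xi_0)$, let $\iota(\tau,\xi)\in T^*\R^k$ be the value at time $\tau$ of the trajectory issuing from $(0,\xi)$. Since $\partial_\tau\Exp(0,\xi_0)=\nabla q(\xi_0)\neq0$, the map $\iota$ is an immersion near $(0,\xi_0)$. Its image is the flow-out of the isotropic submanifold $\{0\}\times\Sigma$ of $\{H=1\}$. It is therefore Lagrangian and contained in $\{H=1\}$.

Let $O$ be a neighbourhood of $(0,\xi_0)$ in $\R\times\Sigma$. We take it so small that $\iota$ is an embedding on $O$, and that
\[
\zeta(x,\xi)=(\xi\cdot Y_1(x),\dots,\xi\cdot Y_k(x))\notin\RR\qquad\text{for all }(x,\xi)\in\iota(O).
\]
Choose $(\tau_*,\xi_*)\in O\cap\{\tau>0\}$ at which the rank of $\Exp$ on this set is maximal. By the constant rank theorem, $\iota$ maps a neighbourhood of this point onto a Lagrangian submanifold $\Lambda$ whose projection to $\R^k$ is a submanifold $N$. The dimension of $N$ is the rank in question.

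Let $f$ be a smooth real function, defined locally on $\R^k$, that vanishes on $N$. As a function on $T^*\R^k$ it vanishes on $\Lambda$, so its Hamiltonian vector field is tangent to $\Lambda$. Thus, if $(x,\xi)\in\Lambda$, then $(x,\xi+u\,df(x))\in\Lambda$ for small $u$. Since $H=1$ on $\Lambda$,
\[
q(\zeta(x,\xi)+uv)=1,\qquad\text{where }v=(Y_1f(x),\dots,Y_kf(x)).
\]
This holds for small $u$, hence for all $u$ because $q$ is a polynomial. As $\zeta(x,\xi)\notin\RR$, we conclude that $v\in I(q)$. In other words, $Y_af(x)=0$ for all $a\in V(q)$.

The fields $Y_a$, $a\in V(q)$, are therefore tangent to $N$, and so are their iterated commutators. By Proposition \ref{prp:model}(a), $\dim N=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iv)]
Suppose that $k\geq2$ and that the projections $\mathbf 1_{[0,\lambda)}(|\opL|)$ are uniformly bounded on $L^p$ for large $\lambda$. Let $G$ be a smooth bump. For small $\epsilon>0$ put $F_\epsilon(\lambda)=G((|\lambda|-1)/\epsilon)$. Each operator $F_\epsilon(t\opL)$ is an integral of the projections against a measure of total variation $\|G'\|_1$. By Proposition \ref{prp:transplant},
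\[
\sup_{\epsilon,\,t}\|F_\epsilon(tq)\|_{\MM_p}<\infty.
\]
In particular $q$ is tame. As in the previous proof, we may assume that $Z=\Sigma\setminus\overline\RR$ is nonempty.

For $z\in Z$ and $t>0$ we have $F_\epsilon(q(z+\epsilon ty))\to G(t\nabla q(z)\cdot y)$ as $\epsilon\to0$. By (A)--(C) and Lemma \ref{lem:moving}, the tangent space $\nabla q(z)^\perp$ equals a fixed hyperplane $\Pi$ on some open subset of $Z$. For $z$ in this subset, $q=1$ on an open piece of $z+\Pi$, hence on all of it. Since $z\notin\RR$, this forces $\Pi\subseteq I(q)$, that is, $\dim V(q)=1$. But a single vector field cannot be bracket-generating in dimension $k\geq2$.
\end{proof}

\section{Operators of full effective dimension}\label{s:full}

\begin{prp}\label{prp:full}
We have $n(P)=d$ if, on some nonempty open set $\Omega\subseteq M$, one of the following holds.
\begin{enumerate}[label=(\alph*),leftmargin=2em]
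\item The set $\{u\in C_c^\infty(\Omega):\|u\|_2+\|Pu\|_2\leq1\}$ is relatively compact in $L^2$.
\item $P$ is hypoelliptic and of positive order on $\Omega$.
\end{enumerate}
\end{prp}

\begin{proof}
In case (b), first shrink $\Omega$ so that $P$ has order exactly $m'\geq1$ at each of its points. Suppose that $n(P)<d$. Then $\Omega$ contains a chart, centred at $0$, in which $P$ has no $x_d$-derivatives. In this chart $P$ commutes with multiplication by functions of $x_d$.

In case (a), take a nonzero test function $u$ supported in the chart. The functions $e^{ijx_d}u$ have constant graph norm and constant $L^2$ norm, and they tend weakly to zero as $j\to\infty$. This contradicts compactness.

In case (b), fix an integer $N>d/2$. Hypoellipticity and the closed graph theorem give an integer $N'$ such that
\[
\|u\|_{H^{N+1}}\leq C\bigl(\|Pu\|_{H^{N'}}+\|u\|_{H^N}\bigr)
\]
for all test functions $u$ supported in a fixed compact neighbourhood of $0$. On a small enough ball the last term is absorbed by Poincar\'e's inequality, so that $|u(0)|\leq C\|Pu\|_{H^{N'}}$. By the Hahn--Banach theorem and formal self-adjointness, there is a distribution $E$ on this ball with $PE=\delta_0$.

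Now $P(x_dE)=0$, so $v=x_dE$ is smooth. For every $c$ we also have $P(\mathbf 1_{\{x_d>c\}}v)=0$. Hence $\mathbf 1_{\{x_d>c\}}v$ is smooth, and $v$ vanishes on $\{x_d=c\}$. Thus $v=0$, and $E$ is supported in $\{x_d=0\}$. Since $E$ is smooth away from $0$, it is a nonzero combination of derivatives of $\delta_0$. But then $PE$ has order at least $m'\geq1$ as a distribution, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If $\opL$ has compact resolvent, then Proposition \ref{prp:full}(a) applies. The hypoelliptic case is Proposition \ref{prp:full}(b), and it includes Rockland operators by the theorem of Helffer and Nourrigat \cite{HN}. The last assertion follows by combining Theorem \ref{thm:main}(i) with the upper bound of \cite{HZ}.
\end{proof}

\end{document}
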